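# Algebraic Separatrices and Transverse Projective Structures for Holomorphic Foliations of Codimension One

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that a codimension one holomorphic foliation on a projective manifold is transversely projective whenever its separatrices are algebraic. Nothing is assumed about the degree, the holonomy or the analytic type of the singularities. The result follows from an inequality on surfaces: on an adapted model of a foliation which is not transversely projective, the Camacho–Sad indices of the transcendental separatrices have negative sum. We identify this sum with the self-intersection of the logarithmic normal bundle, and then truncate Godbillon–Vey sequences by means of vanishing theorems and Hodge theory.

**Keywords:** Holomorphic Foliations. Separatrices. Transverse Projective Structures.

## 1 Introduction

Codimension one foliations of degree $d$ on $\mathbb P^n$ correspond to forms $\omega=\sum A_i\,dx_i$ with coprime homogeneous coefficients of degree $d+1$, subject to $\sum x_iA_i=0$ and $\omega\wedge d\omega=0$. For $d=2$ and $n\ge3$, Cerveau and Lins Neto [CL96] found that they fill six irreducible components:

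1. two rational and two logarithmic components;
2. the exceptional component, whose degree for $n=3$ was computed by Rossini and Vainsencher [RV];
3. the linear pull-backs of plane foliations.

In the first five components, the separatrices of a general member lie on algebraic hypersurfaces, and the foliation can be integrated explicitly. In the sixth, both properties fail. We show that the first property implies the second, in every degree and on every projective manifold.

The appropriate notion of integrability is the following. A foliation $\mathcal F$ defined by a rational form $\omega_0$ is *transversely projective* if there are rational forms $\omega_1,\omega_2$ with
$$d\omega_0=\omega_0\wedge\omega_1,\qquad d\omega_1=2\,\omega_0\wedge\omega_2,\qquad d\omega_2=\omega_1\wedge\omega_2. \tag{1}$$
Loray, Pereira and Touzet [LPT, Theorem D] classified these foliations. Each is defined by a closed rational form on a generically finite cover, or is a rational pull-back of a Riccati foliation over a curve, or of a tautological Riccati foliation over a polydisk Shimura orbifold.

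On a surface, a *separatrix* is an irreducible formal invariant curve through a singular point. Call it *isolated* if its strict transform in the minimal reduction of singularities passes through a singular point. There are finitely many isolated separatrices.

**Theorem 1.** *Let $\mathcal F$ be a codimension one foliation on a complex projective manifold $X$ of dimension at least two. Let $S\subset X$ be a general complete intersection surface ($S=X$ if $\dim X=2$). Suppose that some invariant algebraic hypersurface, possibly empty, contains all the isolated separatrices of $\mathcal F|_S$ at the points of $S\cap\operatorname{Sing}\mathcal F$. Then $\mathcal F$ is transversely projective.*

*In particular, a foliation on a projective surface is transversely projective or has a separatrix which lies on no algebraic curve.*

We obtain Theorem 1 from a numerical criterion. Let $\mathcal F$ be a foliation on a smooth projective surface, with normal bundle $N$, and let $D$ be an invariant curve with simple normal crossings. Dividing the defining form by an equation of $D$ gives
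$$\omega\in H^0\big(\Omega^1(\log D)\otimes L\big),\qquad L=N(-D).$$
We say that $D$ is *adapted* if $\omega$ has no zero on $D$ and, near each of its zeros, is a unit times the differential of a holomorphic function. An adapted curve exists after blowing up, provided that the saddle-nodes in the reduction of $\mathcal F$ have algebraic weak separatrices.

Let $p$ be a singular point of $\mathcal F$ at which an adapted curve $D=\{y=0\}$ is smooth. There $\mathcal F$ is generated by a field $a(x,y)\partial_x+y\partial_y$, and we put $\lambda_p=\partial_xa(p)$. For a reduced singularity, this is the Camacho–Sad index of the separatrix which leaves $D$.

**Theorem 2.** *If $D$ is adapted, then $\sum_p\lambda_p=L^2$. If this integer is nonnegative, then $\mathcal F$ is transversely projective.*

The closest earlier results are these.

- When $L$ is trivial, $\omega$ is a closed logarithmic form. This is the extremal case of the degree bounds of Cerveau–Lins Neto [CL91] and Brunella–Mendes [BM].
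- Camacho, Lins Neto and Sad [CLS], and Camacho and Scárdua [CS], integrate foliations near an invariant plane curve, under conditions on the holonomy and the singularities.
- Foliations without singularities on surfaces are transversely projective by Brunella's classification; see [FMP].
- Touzet [To] treated pseudoeffective conormal and logarithmic conormal bundles. Section 3.1 belongs to that circle of ideas.

The main work here concerns the opposite sign of $L$.

Our plan is to attach to $(\mathcal F,D)$ an atlas of logarithmic Godbillon–Vey sequences, in the formalism of [CLLPT]. Three cohomology classes obstruct the gluing of their first terms. If we remove these classes at the cost of sufficiently small poles, the fourth form of the sequence must vanish, which gives (1). Section 2 sets this up. Section 3 carries it out, and handles the borderline cases by flat unitary bundles or by a Lie algebra of dimension at most three.

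### 1.1 Notation and conventions

We work over $\mathbb C$. Surfaces are smooth and projective, $H$ is an ample divisor, and $\equiv$ denotes numerical equivalence. We pass freely between line bundles and divisors. A *cover* is a generically finite morphism from a smooth projective surface. On a cover we can make a line bundle or an effective divisor divisible by any given integer [La, §4.1]. An effective divisor $Z$ *kills* a class in $H^1(M)$ if the class maps to zero in $H^1(M(Z))$.

We use the following theorems, in which $\Delta$ has simple normal crossings.

- **(H)** Global logarithmic forms with values in a flat unitary bundle on $S$ are closed, and inject into the cohomology of $S\setminus\Delta$ [De, Ti].
- **(B)** A line bundle with a nonzero map to $\Omega^1(\log\Delta)$ is not big (Bogomolov; see [EV, §6]).
- **(V)** If $P$ is a nef $\mathbb Q$-divisor with $P^2>0$, then $H^1(\mathcal O(-\lceil P\rceil))=0$ [Sa].
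- **(U)** If $V$ is an $H$-stable bundle of rank two with $c_1^2=4c_2$, then $\mathbb P(V)$ comes from an irreducible representation of $\pi_1(S)$ in $\mathrm{PU}(2)$ [Do].
- **(T)** Three pairwise disjoint connected effective divisors with proportional classes are rational multiples of fibers of a morphism onto a curve [Tt].
- **(K)** If $f:S\to B$ maps onto a curve and $M$ is numerically the pull-back of an ample $\mathbb Q$-divisor, then $H^1(B,f_*(K_S\otimes M))=0$ and $R^1f_*(K_S\otimes M)$ is torsion free [Ko, Theorem 10.19].
- **(A)** If $\chi$ is a non-torsion character of $\pi_1(S\setminus\Delta)$ and $\theta\in H^1(S\setminus\Delta,\mathbb C_\chi)$ is nonzero, then $\chi$ and $\theta$ are pulled back from an orbifold curve [ACM, Theorem 5.1].

## 2 Description of the Transverse Structure

### 2.1 Godbillon–Vey sequences

A *sequence* for $\mathcal F$ is a formal series $\alpha=\sum_{k\ge0}\omega_kz^k$ of meromorphic 1-forms such that $\omega_0$ defines $\mathcal F$ and $d\alpha=\alpha\wedge\alpha'$. Here $d$ acts on the coefficients and the prime is $\partial_z$. Explicitly,
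$$d\omega_k=\sum_{i+j=k+1}j\,\omega_i\wedge\omega_j. \tag{2}$$
When $\omega_3=0$, the first three equations are (1). Conversely, a solution of (1) is a sequence of degree at most two in $z$. A vector field $v$ with $\omega_0(v)=1$ yields the sequence
$$\omega_k=\mathcal L_v^k\omega_0/k!. \tag{3}$$

A *substitution* $\varphi=az+\cdots$, with meromorphic coefficients and $a\ne0$, acts on sequences by
$$\alpha^\varphi=\frac{d\varphi+\alpha\circ\varphi}{\varphi'}.$$
The $k$-th coefficient of $\alpha^\varphi$ depends only on $\omega_0,\dots,\omega_k$ and on $\varphi$ modulo $z^{k+2}$. Möbius substitutions preserve series of degree at most two. Direct expansion gives
$$\begin{aligned}
\varphi&=az: &(\omega_0,\omega_1,\omega_3)&\mapsto(\omega_0/a,\ \omega_1+da/a,\ a^2\omega_3),\\
\varphi&=z/(1-fz): &(\omega_0,\omega_1,\omega_3)&\mapsto(\omega_0,\ \omega_1-2f\omega_0,\ \omega_3),\\
\varphi&=z+bz^3+ez^4+\cdots: &\omega_3&\mapsto\omega_3+db-2b\omega_1-4e\omega_0.
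\end{aligned}\tag{4}$$

**Lemma 1.** *Two sequences for $\mathcal F$ differ by a unique substitution. On a surface, suppose that both have coefficients in $\Omega^1(\log D)$, and that their initial forms have isolated zeros as sections of this bundle. Then the substitution has holomorphic coefficients and $a$ is a unit.*

*Proof.* A linear substitution matches the initial forms. If the sequences agree below order $k$, then (2) for $d\omega_{k-1}$ shows that their $k$-th forms differ by $h\omega_0$ for some function $h$. The substitution $z+uz^{k+1}$ fixes the lower forms and adds $-(k+1)u\omega_0$ to $\omega_k$. Existence and uniqueness follow by induction. In the logarithmic case $a^{\pm1}$ and $h$ are holomorphic off a discrete set, hence everywhere. $\square$

Fix rational $v$ and $\omega_0$ with $\omega_0(v)=1$, and let $\alpha$ be given by (3). Write $\{g,v\}=v^3g/vg-\frac32(v^2g/vg)^2$.

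**Lemma 2.** *The foliation is transversely projective if and only if*
$$(\omega_3+db-2b\omega_1)\wedge\omega_0=0 \tag{5}$$
*has a rational solution $b$. For any nonconstant local meromorphic first integral $g$, the function $-\frac16\{g,v\}$ solves (5). If $g$ is a submersion, the local meromorphic solutions are*
$$b=-\tfrac16\{g,v\}+q(g)\,(vg)^2,\qquad q\text{ meromorphic}. \tag{6}$$

*Proof.* Given $b$, we can choose $e$ in (4) so that the new $\omega_3$ vanishes. Conversely, suppose that $\alpha^\varphi$ has degree at most two. Composing $\varphi$ with a Möbius substitution, we may take $\varphi=z+bz^3+\cdots$, and then $b$ solves (5).

Locally $\alpha=(dg)^\psi$, where $\psi=\sum_{k\ge1}v^k(g)z^k/k!$. For $b=-\frac16\{g,v\}$ and a suitable $e$, the series $\psi\circ(z+bz^3+ez^4)$ is Möbius modulo $z^5$. So this $b$ is a solution. Since $\omega_1$ equals $d\log(vg)$ modulo $\omega_0$, the homogeneous equation has the solutions $q(g)(vg)^2$. $\square$

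**Lemma 3.** *The foliation $\mathcal F$ is transversely projective if either of the following is:*

*(a) its pull-back by a generically finite morphism;*

*(b) its restriction to a general complete intersection surface $S\subset X$.*

*Proof.* For (a), take the normalized trace of a solution of (5).

For (b), the defining form restricted to $S$ has finitely many zeros. Choose a complete intersection curve $\Gamma\subset S$ avoiding them. Near a point of $\Gamma$, a submersion $g$ defining $\mathcal F$ restricts to a submersion on $S$. A rational solution on $S$ determines $q$ in (6). The same $q$ gives a local solution on $X$, which is independent of $g$ by the chain rule for the Schwarzian derivative.

We obtain a meromorphic solution near $\Gamma$. It is rational, because formal-rational functions along a positive-dimensional complete intersection in $X$ are rational [Ha, Chapter V]. $\square$

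### 2.2 Construction of a logarithmic atlas

**Definition 1.** A *logarithmic atlas* for $\mathcal F$ on $(S,D)$ consists of an analytic open cover $(U_i)$ and sequences $\alpha_i=\sum\omega_{i,k}z^k$ with coefficients in $\Omega^1(\log D)(U_i)$. We require that the substitutions $\varphi_{ij}=a_{ij}z+\cdots$ with $\alpha_j=\alpha_i^{\varphi_{ij}}$ be holomorphic, with $a_{ij}$ a unit.

The $\varphi_{ij}$ form a cocycle. The $a_{ij}$ define a line bundle $L$, and the $\omega_{i,0}$ define a nonzero section $\omega$ of $\Omega^1(\log D)\otimes L$. We allow $\omega$ to vanish on curves, and $D$ may be any simple normal crossing divisor. Thus we may enlarge $D$, and atlases pull back to covers.

**Proposition 1.** *If $D$ is adapted, then $\mathcal F$ has a logarithmic atlas with $L=N(-D)$, and $L^2=\sum\lambda_p$.*

*Proof.* Near a point where $\omega\neq0$, use (3) with a holomorphic field $v$ tangent to $D$. Near a zero of $\omega$, use $\alpha=dg$. By Lemma 1 this is an atlas.

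The index formulas of [Br, Chapters 2–3] read
$$N^2=\sum\mathrm{BB},\qquad D^2=\sum\mathrm{CS},\qquad N\cdot D=D^2+\sum\mathrm{GSV}.$$
Hence $L^2=\sum(\mathrm{BB}-\mathrm{CS}-2\,\mathrm{GSV})$. Points outside $D$ contribute zero, since $\mathcal F$ is Hamiltonian there. The residues below are taken at $x=0$, after setting $y=0$.

At a smooth point of $D$, with generator $a\partial_x+y\partial_y$, the contribution is
$$\operatorname{Res}\frac{(1+a_x)^2-1-2a_x}{a}\,dx=\operatorname{Res}\frac{a_x^2}{a}\,dx=a_x(0).$$
At a corner we may take the generator $xa\partial_x+y\partial_y$. The contribution is
$$\operatorname{Res}\left(\frac{(1+a+xa_x)^2-(1+a)^2}{xa}-\frac{2a_x}{a}\right)dx=\operatorname{Res}\frac{xa_x^2}{a}\,dx=0.\qquad\square$$

### 2.3 Obstructions to gluing

Given an atlas, write
$$\varphi_{ij}=\mu_{ij}\circ(z+b_{ij}z^3+e_{ij}z^4+\cdots),\qquad \mu_{ij}=\frac{a_{ij}z}{1-c_{ij}z}.$$
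The $\mu_{ij}$ form a cocycle. It defines a $\mathbb P^1$-bundle with a section $z=0$, whose normal bundle is $L$. This is the bundle of lines in an extension
$$0\to\mathcal O\to V\to L\to0. \tag{7}$$
Let $o_1\in H^1(L^{-1})$ be the class of $(c_{ij})$; up to sign, it is the class of (7).

The $b_{ij}$ define a class $o_2\in H^1(L^{-2})$. If $o_2=0$, holomorphic substitutions $z+b_iz^3$ make $\varphi_{ij}$ equal to $\mu_{ij}$ modulo $z^4$.

Suppose that $Z_1$ kills $o_1$. After substitutions $z/(1-f_iz)$ with $f_i\in\mathcal O(Z_1)$, the transitions become
$$a_{ij}\big(z+b_{ij}z^3+(e_{ij}+f_jb_{ij})z^4+\cdots\big).$$
The coefficients $e_{ij}+f_jb_{ij}$ define a third class $o_3\in H^1(L^{-3}(Z_1))$.

**Proposition 2.** *(a) If $o_1=0$, then $\mathcal F$ is transversely projective.*

*(b) Suppose that $Z_k$ kills $o_k$ for $k=1,2,3$. Let $Y$ be a divisor with $Y\ge Z_1+Z_2$ and $Y\ge Z_1+Z_3$. Then either $\mathcal F$ is transversely projective, or on some blowup $\pi$ of $S$ there is a nonzero map*
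$$\pi^*\mathcal O(2L-Y)\longrightarrow\Omega^1(\log\Delta), \tag{8}$$
*with $\Delta$ a simple normal crossing divisor.*

*Proof.* (a) Take $Z_1=0$. The new forms $\omega_{i,1}$ define a logarithmic connection on $L$. Its curvature is a global logarithmic 2-form, whose class in $H^2(S\setminus D)$ is a constant multiple of $c_1(L)$. This class lies in $F^2\cap\overline{F^2}\cap W_2=0$. By (H) the curvature vanishes. A rational trivialization of $L$ then gives (1) with $\omega_2=0$.

(b) Further substitutions $z+b_iz^3+e_iz^4$, with $b_i\in\mathcal O(Z_2)$ and $e_i\in\mathcal O(Z_1+Z_3)$, make the transitions linear modulo $z^5$. By (4), the new coefficients of $z^3$ are
$$\tau_i=\omega_{i,3}+db_i-2b_i\omega_{i,1}+4(b_if_i-e_i)\omega_{i,0}.$$
They glue to a meromorphic form $\tau$ with values in $L^{-2}$. On a log resolution of $D+Z_2$, this is a section of $\Omega^1(\log\Delta)\otimes\pi^*\mathcal O(Y-2L)$. If $\tau\ne0$ we get (8). If $\tau=0$, a rational trivialization of $L$ gives (1). $\square$

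### 2.4 Summary

Proposition 1 reduces Theorem 2 to the following statement.

**Theorem 3.** *A foliation with a logarithmic atlas such that $L^2\ge0$ is transversely projective.*

By Lemma 3(a), we may pass to covers while proving it.

## 3 Construction of the Projective Structure

### 3.1 The case $L\cdot H\le0$

If $L\cdot H=0$, then $L\equiv0$ by the Hodge index theorem. So $L$ is flat unitary and $\omega$ is closed by (H). This gives (1) with $\omega_2=0$.

Let $L\cdot H<0$. Then $L^2=0$, since otherwise $L^{-1}$ would be big, against (B). Passing to a cover, write $L=M^{\otimes 2}$. The form $\omega$ defines a logarithmic Higgs field on $M^{-1}\oplus M$, mapping the first summand to the second. The only saturated invariant line subsheaf is $M$, which has negative degree. So this Higgs bundle is stable, with vanishing Chern numbers.

By Mochizuki's correspondence [Mo], such a Higgs bundle has a pluriharmonic metric on $S\setminus D$ adapted to the trivial parabolic structure, unique up to scale. Uniqueness, applied to $\operatorname{diag}(t,t^{-1})$ with $|t|=1$, makes the two summands orthogonal. We therefore have a polarized complex variation of Hodge structure [Si]. Its period map $g$ is a multivalued holomorphic map from $S\setminus D$ to the unit disc, with Möbius monodromy and differential $\omega$.

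Thus $-\frac16\{g,v\}$ is a meromorphic solution of (5) on $S\setminus D$. At a general point of $D=\{y=0\}$, choose coordinates with $\omega(\partial_y)\ne0$ for $y\ne0$. On each punctured disc $x=\mathrm{const}$, the map $g$ induces a smooth hyperbolic metric. By Nitsche's theorem the puncture is conical or a cusp; see [FSX]. So $\{g,\partial_y\}$ has at most a double pole along $D$.

Our solution therefore extends meromorphically outside a finite set, and is rational. Lemma 2 concludes this case.

### 3.2 The case where $L$ is big

From now on $L\cdot H>0$. As $L^2\ge0$, the class of $L$ is pseudoeffective. Let $L=P+R$ be its Zariski decomposition, with nef part $P$.

Assume $P^2>0$. By (V), $H^1(L^{-k}(\lfloor kR\rfloor))=0$ for all $k\ge1$. So Proposition 2(b) applies with
$$Z_1=\lfloor R\rfloor,\quad Z_2=\lfloor2R\rfloor,\quad Z_3=\lfloor3R\rfloor-\lfloor R\rfloor,\quad Y=\lfloor3R\rfloor.$$
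We have $2L-Y\ge2P-R$, while
$$(2P-R)^2=3P^2+L^2>0,\qquad(2P-R)\cdot P>0.$$
Hence $2L-Y$ is big. By (B) there is no map (8), and $\mathcal F$ is transversely projective.

### 3.3 Null curves

If $P^2=0$, then $R^2=L^2\ge0$ forces $R=0$. So it remains to treat the case where $L$ is nef, $L^2=0$ and $L\not\equiv0$.

**Definition 2.** An effective divisor is *null* if it is numerically a positive multiple of $L$. A *null curve* is the support of a connected null divisor.

By the index theorem, an effective $Z\neq0$ is null exactly when $L\cdot Z=0$ and $Z^2\ge0$. Every irreducible component of a null divisor is orthogonal to all null divisors. It follows that:

- the connected components of a null divisor are null;
- distinct null curves are disjoint;
- null divisors with the same connected support are proportional.

The next lemma is a variant of the argument of Mumford and Reider.

**Lemma 4.** *Let $M\equiv mL$ with $m>0$, and let $0\to\mathcal O\to W\to M\to0$ be a nonsplit extension. Then either $W$ is $H$-stable, or the extension class is killed by a null divisor $Z\equiv tL$ such that $t\le m/2$ and $M(-Z)|_Z$ is trivial.*

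*Proof.* Suppose that $W$ has a saturated line subsheaf of degree at least $M\cdot H/2>0$. It maps nontrivially to $M$, so it equals $M(-Z)$ with $Z$ effective. Then $Z$ kills the extension class, and so $Z\ne0$.

The quotient is $I\otimes\mathcal O(Z)$, where $I$ is an ideal of finite colength $\ell$. From $c_2(W)=0$ we get
$$Z^2=M\cdot Z+\ell,\qquad(M-2Z)^2=4\ell\ge0.$$
Since $(M-2Z)\cdot H\ge0$, the class $M-2Z$ lies in the closed positive cone. Therefore $-2M\cdot Z=M\cdot(M-2Z)\ge0$, and $M\cdot Z=0$ because $M$ is nef.

So $Z$ is null, $\ell=0$ and $t\le m/2$. Finally, along $Z$ the subbundle $M(-Z)$ maps to zero in $M$, so it coincides there with $\mathcal O$. $\square$

If $W$ is stable, (U) makes $\mathbb P(W)$ flat unitary. The section $\mathcal O\subset W$ then gives an equivariant map $g$ from the universal cover of $S$ to $\mathbb P^1$. Its differential is a nonzero section of $\Omega^1\otimes M$. The semipositive form $\Theta=dd^c\log(1+|g|^2)$ represents a positive multiple of $c_1(L)$.

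We now distinguish cases by the number of null curves.

### 3.4 No null curves

By Proposition 2(a) we may assume $o_1\ne0$. Then the bundle $V$ of (7) is stable, by Lemma 4. Let $g,\Theta$ be the associated map and form.

We claim that $H^1(L^{-2})=0$. Otherwise Lemma 4 gives a second stable extension, with map $\tilde g$ and form $\tilde\Theta$. Since $\int\Theta\wedge\tilde\Theta=0$, we have $dg\wedge d\tilde g=0$. So $d\tilde g/dg$ is a rational section of $L$.

Along each component $C$ of the divisor of this section, $g$ or $\tilde g$ is constant. Hence $L\cdot C=0$. Write the divisor as $E_+-E_-$, with $E_\pm$ effective and without common components. Then $E_+\ne0$ and $E_+^2=E_+\cdot E_-\ge0$. Thus $E_+$ is null, a contradiction.

So $o_2=0$, and we may assume that $\varphi_{ij}=\mu_{ij}$ modulo $z^4$. The truncations $\bar\alpha=\omega_0+\omega_1z+\omega_2z^2$ then define a logarithmic connection on $\mathbb P(V)$. By (2), its curvature is
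$$d\bar\alpha-\bar\alpha\wedge\bar\alpha'=3\,\omega_0\wedge\omega_3\,z^2.$$
Let $\beta$ be the flat unitary connection, and put $\gamma=\bar\alpha-\beta=\gamma_0+\gamma_1z+\gamma_2z^2$. This is a logarithmic form with values in the flat unitary adjoint bundle. It is closed by (H), so the curvature of $\bar\alpha$ also equals
$$-\gamma\wedge\gamma'=-\gamma_0\wedge\gamma_1-2\gamma_0\wedge\gamma_2\,z-\gamma_1\wedge\gamma_2\,z^2.$$
Comparing the two expressions gives $\gamma_0\wedge\gamma_1=\gamma_0\wedge\gamma_2=0$.

If $\gamma_0\ne0$, then $\gamma_1\wedge\gamma_2=0$ as well, and $\bar\alpha$ is flat. If $\gamma_0=0$, then the flat connection $\beta$ has initial form $\omega$. In either case, a rational trivialization of $\mathbb P(V)$ sending the section to $z=0$ gives (1).

### 3.5 One or two null curves

No cover of $S$ has three null curves. Indeed, by (T) it would have a fibration with null fibers, and the images of these would be infinitely many null curves on $S$. Replace $S$ by a finite étale cover with the largest possible number of null curves.

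**Step 1.** *Let $g\neq0$ be a holomorphic section of a flat unitary line bundle near a null curve $C$, on $S$ or on a cover. If $g$ vanishes on $C$, then it has no other zeros nearby, and no power of $g$ is a function.*

The divisor of $g$ has degree zero on a null divisor supported on $C$, and so does every component of $C$. Hence no other component of $\operatorname{div}g$ meets $C$. In particular, the sets $\{|g|\le\epsilon\}$ are compact for small $\epsilon$. If a power of $g$ were a function, its level sets would give infinitely many null curves.

**Step 2.** *A line bundle $M\equiv mL$ with $m>0$ is not torsion on two distinct null curves.*

First let $\chi\equiv0$ be torsion on a null curve $C$. We claim that $\chi$ is torsion. If not, the Jacobians of the components of $C$ do not generate $\operatorname{Alb}(S)$. The map to the quotient is then nonconstant and contracts $C$. As $C$ supports a divisor of square zero, the image is a curve and the fibers are null. This is impossible.

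Now let $M$ be torsion on $C$ and on $C'$. A multiple of $M$ differs from a null divisor on $C$ by a numerically trivial bundle. That bundle is torsion on $C'$, hence torsion. The same holds with the curves exchanged. So null divisors on $C$ and on $C'$ are linearly equivalent, and they span a pencil of null divisors. This is again impossible.

**Step 3.** *The stable alternative of Lemma 4 does not occur.*

Suppose it does, with map $g$ and form $\Theta$, and let $C$ be a null curve. Since $\int_C\Theta=0$, the map $g$ is constant along $C$. Normalize a branch to vanish there. On a neighborhood $T$ which retracts onto $C$, this branch is a section of a flat unitary line bundle. By Step 1, its divisor $Z$ is a null divisor on $C$.

Give $\mathcal O(Z)$ a metric of curvature $\kappa\Theta$, with $\kappa>0$, and let $s$ be its canonical section. The function
$$h=\log|s|^2-\log|g|^2+\kappa\log(1+|g|^2)$$
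is pluriharmonic on $T$, hence constant on $C$. So $\partial h$ has a holomorphic primitive on $T$ vanishing on $C$. By Step 1 this primitive is zero, and $h$ is constant.

The identity $h=\mathrm{const}$ continues analytically to the universal cover of $S$. It shows that every branch of $g$ takes only the values $0$ and $\infty$ on $C$. As the monodromy is irreducible, the orbit of $0$ is $\{0,\infty\}$. The stabilizer of $0$ defines an étale double cover in which $C$ splits into two curves. This contradicts the choice of $S$.

**Step 4.** *Either $o_1=0$, or Proposition 2(b) applies with $2L-Y\equiv\varepsilon L$ and $\varepsilon>0$.*

Let $o_1\neq0$. By Lemma 4 and Step 3, it is killed by a null divisor $Z_1\equiv t_1L$ with $t_1\le\frac12$. Moreover, $M=L(-Z_1)$ is trivial on $Z_1$.

Suppose first that there is one null curve. Lemma 4 lets us kill $o_2$ and $o_3$ by divisors $Z_2\equiv t_2L$ and $Z_3\equiv t_3L$, null or zero, with
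$$t_2\le1,\qquad t_3\le(3-t_1)/2.$$
All these divisors are proportional. So $Y=Z_1+\max(Z_2,Z_3)$ is numerically at most $\frac74L$.

Suppose now that there are two null curves, and let $C$ be one contained in $Z_1$. We claim that $H^1(M^{-k})=0$ for $k\ge1$. Otherwise there is a null divisor $Z$ such that $M^k(-Z)$ is trivial on $Z$ and is numerically a positive multiple of $L$.

- If $C\not\subset Z$, then $M^k(-Z)$ is trivial on both null curves.
- If $C\subset Z$, then the part of $Z$ supported on $C$ defines a bundle which is trivial on both null curves.

Both cases contradict Step 2. So we may take $Z_2=Z_3=2Z_1$ and $Y=3Z_1$, which is numerically at most $\frac32L$.

**Step 5.** *There is no nonzero map (8) with $2L-Y\equiv\varepsilon L$ and $\varepsilon>0$.*

Suppose there is one. On a suitable cover, $2L-Y$ becomes numerically equivalent to an integral null divisor $Z$. We get a nonzero section $\sigma$ of $\Omega^1(\log\Delta)\otimes\chi$ vanishing along $Z$, where $\chi$ is flat unitary.

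By (H), $\sigma$ is closed. Its residues along the components of $\Delta$ which meet $Z$ are flat sections with a zero, so they vanish. Thus $\sigma$ is holomorphic near $Z$. Its local primitives vanishing on $Z$ glue to a section $g$ of $\chi$ near $Z$. By Step 1, $\chi$ is not torsion.

By (H) and (A), both $\chi$ and the class of $\sigma$ come from an orbifold curve. On a general fiber $\sigma$ is an exact logarithmic form, hence zero. So $|g|$ is locally constant along the fibers. Since $\{|g|\le\epsilon\}$ is compact, the general fibers passing close to $Z$ are disjoint from $Z$. They give infinitely many null curves, a contradiction.

Steps 4 and 5, together with Proposition 2, show that $\mathcal F$ is transversely projective.

### 3.6 At least three null curves

By (T), there is a morphism $f:S\to B$ onto a curve, with connected null fibers. By (K) and duality,
$$h^1(S,L^{-k})=h^0\big(B,R^1f_*(K_S\otimes L^k)\big),\qquad k\ge1, \tag{9}$$
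and the sheaves on the right are torsion free.

If $L$ is nontrivial on a general fiber, the sheaf for $k=1$ has rank zero. Then $o_1=0$ and we are done. Otherwise $L$ is represented by a rational combination of fibers. After a base change we have $L=f^*A$, with $\deg A>0$.

**The transitions come from $B$.** As $R^1f_*K_S=K_B$, formula (9) shows that the injection $H^1(B,A^{-k})\to H^1(S,L^{-k})$ is bijective.

Let $P_k$ be the principal bundle defined by the $\varphi_{ij}$ modulo $z^{k+1}$. Then $P_1$ is the pull-back of the frame bundle $Q_1$ of $A$. Suppose that $P_k=f^*Q_k$. The bundle $Q_k$ lifts to the next order, because $H^2(B,A^{-k})=0$. Any two lifts of $P_k$ differ by a class in $H^1(S,L^{-k})$, and such a class comes from $B$. So there is a compatible system with $P_k=f^*Q_k$ for all $k$.

Let $\mathcal W_k$ be the vector bundle associated with $Q_{k+1}$ whose fiber is the space of vector fields $(\mathbb C[z]/z^{k+1})\partial_z$. It has a filtration with graded pieces
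$$A,\ \mathcal O,\ A^{-1},\ \dots,\ A^{1-k}. \tag{10}$$
The Lie bracket gives bundle maps $\mathcal W_{k+1}\otimes\mathcal W_{k+1}\to\mathcal W_k$.

**A nef bundle.** Take a smooth ample curve $\Gamma\not\subset D$. Enlarge $D$, blowing up if needed, so that it contains the fibers over $\Sigma=f(\Gamma\cap D)$. Restriction to $\Gamma$, followed by the trace to $B$, gives a splitting
$$f_*\Omega^1_S(\log D)=\Omega^1_B(\log\Sigma)\oplus\mathcal K.$$
A nonzero element of $\mathcal K$ has nonzero restriction to the general fiber.

We claim that $\mathcal K^\vee$ is nef. Otherwise, after a finite base change, $\mathcal K$ contains a line bundle of positive degree. After a further base change, this line bundle has two independent sections. They give global logarithmic forms $\sigma$ and $h\sigma$ on a cover of $S$, where $h$ is a nonconstant function on the new base. Both are closed by (H), so $dh\wedge\sigma=0$. Then $\sigma$ vanishes on the fibers, a contradiction.

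Since the transitions come from $B$, the $\mathcal K$-components of the $\alpha_i$ transform as vector fields in $z$. They define compatible maps $\mathcal K^\vee\to\mathcal W_k$.

**A Lie algebra of dimension at most three.** Trivialize the $Q_k$ compatibly over $K=\mathbb C(B)$. Choose a nonconstant $t\in K$ and a basis $(\xi_i)$ of $\mathcal K\otimes K$. The atlas becomes a rational sequence
$$\alpha=\sum_i\xi_iX_i+dt\;X_0,\qquad X_0,X_i\in K[[z]].$$
If $X_i(0)=0$ for all $i\ge1$, then $\mathcal F$ is the fibration $f$ and we are done. Assume otherwise. Let $\mathfrak g$ be the $K$-Lie algebra generated by the $X_i$, $i\ge1$, for the bracket $[X,\tilde X]=X\tilde X'-\tilde XX'$.

Consider the span of the brackets of length at most $m$, and let $r$ be its dimension. For large $k$, it is the generic fiber of the image of a map
$$\bigoplus_{j=1}^m(\mathcal K^\vee)^{\otimes j}\longrightarrow\mathcal W_k.$$
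This image is a quotient of a nef bundle, so its degree is nonnegative. By (10), its degree is at most
$$\big(1+0-1-\cdots+(2-r)\big)\deg A=\frac{r(3-r)}2\deg A.$$
Hence $r\le3$ for every $m$, and $\dim_K\mathfrak g\le3$.

**The sequence is quadratic.** The equation $d\alpha=\alpha\wedge\alpha'$ reads
$$\sum_i dt\wedge\xi_i\,\big(\partial_tX_i-[X_0,X_i]\big)=\sum_{i<j}\xi_i\wedge\xi_j\,[X_i,X_j]-\sum_id\xi_i\,X_i.$$
The right side takes values in $\mathfrak g$, and the forms $dt\wedge\xi_i$ are linearly independent over $K$. So the derivation $\partial_t-\operatorname{ad}X_0$ sends the generators into $\mathfrak g$, and therefore preserves $\mathfrak g$.

Now use Lie's classification of finite-dimensional transitive algebras of formal vector fields in one variable. After a substitution over a finite extension of $K$, the algebra $\mathfrak g$ is spanned by $\{1\}$, by $\{1,z\}$ or by $\{1,z,z^2\}$. The preceding computation applies in the new coordinate, where $\partial_t$ preserves $\mathfrak g$. So $X_0$ normalizes $\mathfrak g$, which forces $\deg_zX_0\le2$.

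Thus $\alpha$ has degree at most two, and $\mathcal F$ is transversely projective. This completes the proof of Theorem 3, and with it that of Theorem 2. $\square$

### 3.7 Algebraic separatrices

*Proof of Theorem 1.* Let $\mathcal D$ be the invariant hypersurface. Consider a singular point $p$ of $\mathcal F|_S$ at which $\mathcal F$ is regular. There $\mathcal F$ is given by a submersion $g$, and $\mathcal F|_S$ is given by $d(g|_S)$, which has an isolated zero. If $p\in\mathcal D$, then $\mathcal D=\{g=g(p)\}$ near $p$, so $\mathcal D$ contains all the separatrices at $p$.

Reduce the singularities of $\mathcal F|_S$ lying on $\mathcal D\cup\operatorname{Sing}\mathcal F$. Let $D$ be the union of the invariant exceptional curves and the strict transform of $\mathcal D\cap S$. Blow up its nodes to obtain simple normal crossings.

At every singular point over $\mathcal D\cup\operatorname{Sing}\mathcal F$, both formal separatrices now lie in $D$. So the point is a corner of $D$, and a generator is $xa\partial_x+yb\partial_y$ with $(a(0),b(0))\ne(0,0)$. The other singular points lie outside $D$, and there the foliation is given by an exact form.

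Hence $D$ is adapted and the sum $\sum\lambda_p$ is empty. By Theorem 2, $\mathcal F|_S$ is transversely projective. By Lemma 3(b), so is $\mathcal F$. $\square$

### 3.8 A geometric interpretation of the inequality

Suppose that the singularities are reduced. If the separatrices leaving $D$ closed up into a smooth compact curve, with no other singular points of $\mathcal F$ on it, then $\sum\lambda_p$ would be its self-intersection, by the Camacho–Sad formula. Theorem 2 says that, unless $\mathcal F$ is transversely projective, these separatrices behave numerically like a curve of negative self-intersection, even when they are transcendental.

**Example 1.** A general plane foliation of degree $d\ge2$ has no invariant algebraic curve [Jo]. Blow up its $d^2+d+1$ singular points. The exceptional divisor $D$ is adapted and $L=\mathcal O(d+2)(-2D)$, so
$$\sum\lambda_p=(d+2)^2-4(d^2+d+1)=-3d^2.$$
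For a plane section of a general linear pull-back of degree two, the sum is $-12$. For the other five components, the curve $D$ of Section 3.7 gives the sum $0$. $\square$

**Example 2.** The suspension of a Zariski dense representation of a compact surface group in $\mathrm{PSL}_2(\mathbb C)$ has no singularities. A Hilbert modular foliation for a torsion-free group is singular only at the corners of the invariant cycles which resolve the cusps. So all three types in the classification of [LPT] occur in Theorem 1. $\square$

The converse of Theorem 1 does not hold. The Riccati foliation of a general hypergeometric equation is transversely projective, and its separatrices transverse to the invariant fibers are transcendental.
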